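\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand*{\C}{\mathbb C}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\R}{\mathbb R}
\newcommand*{\Av}{\mathbb E}
\newcommand*{\Bound}{\mathbb B}
\newcommand*{\Comp}{\mathbb K}
\newcommand*{\Calk}{\mathcal Q}
\newcommand*{\Toep}{\mathcal T}
\newcommand*{\Hils}{\mathcal H}
\newcommand*{\Fun}{\mathcal F}
\newcommand*{\KK}{\textup{KK}}
\newcommand*{\K}{\textup K}
\newcommand*{\Ho}{\textup H}
\newcommand*{\ID}{\textup{id}}
\DeclareMathOperator{\Lef}{Lef}
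\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[The Calkin algebra and the strong Novikov conjecture]{Full group
  $C^*$-algebras, the Calkin algebra and the strong Novikov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We embed every countable group, injectively on homology in degrees at least two, into a finitely generated group~$G$ whose full group $C^*$-algebra cannot be distinguished from~$\C$ by $\K$-theory with coefficients in the Calkin algebra, nor by Kasparov theory with values in any separable exact $C^*$-algebra. There is a finitely presented torsion-free group of this kind with infinite-dimensional rational homology. Hence the strong Novikov conjecture for the full group $C^*$-algebra fails after a spatial tensor product with the Calkin algebra: the assembly map vanishes on the whole reduced $\K$-homology of~$BG$. Over such groups, twisting an equivariant Lefschetz invariant by Kasparov modules with exact coefficients recovers only a single integer. The proof finds a Toeplitz algebra in a tower of expanders.
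\end{abstract}

\subjclass[2020]{19K35, 46L80, 20F06}

\maketitle

\section{Introduction}
\label{sec:intro}

Emerson and Meyer~\cite{EM} refine the Lefschetz number of a self-map of a proper $G$-space to a class in equivariant $\K$-homology. For a cocompact action, this class has an index in the $\K$-theory of the full group $C^*$-algebra $C^*(G)$, as do the classes of the signature and Dirac operators. The basic question about all such refinements is how much of them the index remembers, and how this information can be extracted.

The expected answer is Kasparov's strong Novikov conjecture \cite{Kas88,Conspectus}. It asserts that the assembly map
\[
\mu\colon \K_*(BG)\to \K_*\bigl(C^*(G)\bigr)
\]
is rationally injective. A stronger, dual form asserts that the classes in $\K_*(BG)\otimes\Q$ are separated by Fredholm representations of~$G$, that is, by $\KK_*(C^*(G),\C)$. The proofs of the Novikov conjecture by Mishchenko~\cite{Mis} and Kasparov~\cite{Kas88} for large classes of groups go through this dual form.

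For the \emph{reduced} group $C^*$-algebra, rational injectivity was recently disproved by OpenAI~\cite{OpenAI}. The class that vanishes there survives in the full algebra, and injectivity for the full algebra is open (see \cite[\S1]{MTY}).

We show that it fails as badly as possible once we allow one particular coefficient algebra. Let~$\Calk$ be the Calkin algebra and let~$\otimes$ be the spatial tensor product. Coefficients in~$\Calk$ merely shift the degree in $\K$-homology, so that there is an assembly map
\begin{equation}
  \label{eq:mu_Q}
  \mu_\Calk\colon \K_{*+1}(BG)\cong \K_*(BG;\Calk)\to
  \K_*\bigl(\Calk\otimes C^*(G)\bigr).
\end{equation}
We construct groups~$G$ for which the trivial representation induces isomorphisms
\begin{equation}
  \label{eq:point}
  \K_*\bigl(\Calk\otimes C^*(G)\bigr)\cong\K_*(\Calk),
  \qquad
  \KK_*(C^*(G),B)\cong\K_*(B)
\end{equation}
for all separable exact $C^*$-algebras~$B$. They may be chosen finitely generated and containing any given countable group together with its homology in degrees at least two. One of them is finitely presented and torsion-free and has infinite-dimensional rational homology. The first isomorphism says that~$\mu_\Calk$ vanishes on the entire reduced $\K$-homology of~$BG$. The second says that no Kasparov module over an exact $C^*$-algebra detects any part of it. The case $B=\C$ already contradicts the dual form of Kasparov's conjecture.

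With the maximal tensor product in~\eqref{eq:mu_Q}, injectivity would be equivalent to injectivity of~$\mu$. We do not settle that problem.

Our construction builds on several earlier ideas. Groups containing expanders are due to Gromov~\cite{Gromov}. That they have property~(T) is an argument of Gromov and Silberman \cite{Gromov,Silberman}, of which we use a variant. We label graphs using the Lov\'asz Local Lemma, as Osajda does~\cite{Osajda}. Higson, Lafforgue and Skandalis~\cite{HLS} and Ozawa~\cite{Ozawa} showed that the spectral projection of an expander destroys exactness in $\K$-theory. For the reduced algebra, this yields assembly maps with trivial action on the coefficients that are not \emph{surjective} (see \cite[\S9.3.3]{GJV}). Expanders also obstruct Property~(H) of Kasparov and Yu~\cite{Braga}. The closest work is~\cite{OpenAI}. It uses an infinite tower of expanders with a small cancellation labelling and with voltages in the Heisenberg group, and cancels a class by moving it up the tower. We use this scheme as well. The norm estimates in~\cite{OpenAI} concern the regular representation. We replace them by an ergodic theorem for all unitary representations without invariant vectors, and we allow voltages in an arbitrary group. This lets us treat the full algebra and all classes at once.

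Section~\ref{sec:negligible} recalls equivariant indices and gives a name to the property~\eqref{eq:point}. Section~\ref{sec:main} states the two main theorems and their consequences. Sections \ref{sec:tower} and~\ref{sec:Toeplitz} contain the geometric and the analytic half of the construction. Section~\ref{sec:groups} combines them to prove the theorems.

\section{Equivariant indices and negligible groups}
\label{sec:negligible}

All groups are countable and discrete, and they act trivially on coefficient algebras. Homology has integer coefficients unless stated otherwise. We write $\Bound(\Hils)$, $\Comp(\Hils)$ and $\Calk(\Hils)$ for the bounded operators, the compact operators and their quotient. Let $I(G)\subseteq C^*(G)$ be the kernel of the trivial representation.

For a $C^*$-algebra~$D$, let $\K_*(BG;D)$ be the inductive limit of $\KK_*(C(Y),D)$ over the finite subcomplexes $Y\subseteq BG$. The product with the Mishchenko bundle defines
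\[
\mu_D\colon \K_*(BG;D)\to\K_*\bigl(D\otimes C^*(G)\bigr).
\]
Its composite with the trivial representation is induced by the map from~$BG$ to a point. Hence~$\mu_D$ maps the reduced $\K$-homology into the direct summand $\K_*(D\otimes I(G))$.

Let~$X$ be a simplicial complex with a proper cocompact $G$-action that preserves a colouring, and let $\psi\colon X\to X$ be an equivariant cellular map. Emerson and Meyer~\cite{EM} express $\Lef(\psi)\in\KK^G_0(C_0(X),\C)$ as a sum of orbit classes. On indices, their formula reads
\begin{equation}
  \label{eq:Lef}
  \ind\Lef(\psi)=\sum_{\sigma} n_\sigma\,[p_\sigma]
  \in\K_0\bigl(C^*(G)\bigr).
\end{equation}
Here~$\sigma$ runs through representatives for the orbits of simplices, $p_\sigma$ is the averaging projection of the stabiliser of~$\sigma$, and $(-1)^{\dim\sigma}n_\sigma$ is the diagonal entry at~$\sigma$ of the chain map of~$\psi$. A class $\alpha\in\KK^G_*(\C,B)=\KK_*(C^*(G),B)$ turns this into a \emph{twisted Lefschetz number} $L(\psi,\alpha)\in\K_*(B)$. If~$G$ is finite, these numbers determine the index, already for $B=\C$.

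\begin{definition}
  \label{def:negligible}
  Consider the functors
  \[
  \Fun(G)=\K_*\bigl(\Calk\otimes I(G)\bigr)
  \qquad\text{and}\qquad
  \Fun(G)=\KK_*(I(G),B),
  \]
  where~$B$ is any separable exact $C^*$-algebra. A group homomorphism is \emph{negligible} if all these functors map it to zero. A group is \emph{negligible} if its identity map is, that is, if it satisfies~\eqref{eq:point}.
\end{definition}

A composite of homomorphisms is negligible if one factor is. Inner automorphisms act identically on each~$\Fun(G)$.

\begin{lemma}
  \label{lem:MV}
  Let~$\Fun$ be one of the functors above and let $G=G_1*_{G_0}G_2$.
  \begin{enumerate}
  \item If~$G_0$ is trivial, then $\Fun(G)\cong\Fun(G_1)\oplus\Fun(G_2)$.
  \item If the two inclusions of~$G_0$ induce an isomorphism between $\Fun(G_0)$ and $\Fun(G_1)\oplus\Fun(G_2)$, then $\Fun(G)=0$.
  \end{enumerate}
\end{lemma}

\begin{proof}
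  We use Pimsner's theorem~\cite{Pimsner} in the form given in~\cite{FG}. Consider the functions in $C_0(\R,C^*(G))$ with values in $C^*(G_1)$ on the negative axis, in $C^*(G_0)$ at~$0$, and in $C^*(G_2)$ on the positive axis. The inclusion of this subalgebra is a $\KK$-equivalence. The subalgebra is a semi-split extension of $C^*(G_0)$ by the suspension of $C^*(G_1)\oplus C^*(G_2)$. Both facts persist after tensoring with separable subalgebras of~$\Calk$. So there is a Mayer--Vietoris sequence for the functor~$\Fun^+$ that has $C^*(G)$ in place of $I(G)$.

  We have $\Fun^+(G)=\Fun(G)\oplus\Fun^+(\{1\})$ naturally. In both situations, the map between $\Fun^+(G_0)$ and $\Fun^+(G_1)\oplus\Fun^+(G_2)$ is injective for the covariant functor and surjective for the contravariant ones. Thus $\Fun^+(G)$ is its cokernel or its kernel, respectively, and the claims follow.
\end{proof}

\section{Statement of the main results}
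\label{sec:main}

The simplest instance concerns the torus. For $\Gamma=\Z^2$, the Bott element in $\K_0(C^*(\Gamma))$ is the index of the fundamental class of~$B\Gamma$. A Fredholm representation detects it, namely, the Dirac operator on the dual torus. Its product with the generator of $\K_1(\Calk)$ is non-zero. We are going to enlarge~$\Gamma$ so that both detection methods break down while the fundamental class keeps infinite order in homology. The same can be done for any group.

\subsection{The embedding theorems}

\begin{theorem}
  \label{the:fg}
  Every countable group~$\Gamma$ embeds in a finitely generated negligible group~$G$ such that $\Ho_n(\Gamma)\to\Ho_n(G)$ is injective for all $n\ge2$. If\/~$\Gamma$ is torsion-free, so is~$G$. If\/~$\Gamma$ is recursively presented, so is~$G$.
\end{theorem}

\begin{theorem}
  \label{the:fp}
  There is a finitely presented, torsion-free, negligible group~$G$ for which $\Ho_3(G;\Q)$ is infinite-dimensional. There is also a finitely presented negligible group that contains every finitely presented group.
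\end{theorem}

Both theorems are proved in Section~\ref{sec:groups}.

\subsection{The assembly map}

The Chern character identifies the rationalised reduced $\K$-homology of~$BG$ with $\bigoplus_{n\ge1}\Ho_n(G;\Q)$. So the discussion in Section~\ref{sec:negligible} gives:

\begin{corollary}
  \label{cor:assembly}
  If~$G$ is negligible, then
  \[
  \mu_\Calk\colon\K_*(BG;\Calk)\to\K_*\bigl(\Calk\otimes C^*(G)\bigr)
  \]
  vanishes on the reduced $\K$-homology. For the first group in Theorem~\textup{\ref{the:fp}}, its kernel has infinite rank.
\end{corollary}

The vanishing passes to every other $C^*$-completion of the group ring, since these are quotients of $C^*(G)$.

\begin{remark}
  \label{rem:max}
  The maximal tensor product is exact, and $\Bound\otimes_{\max}A$ has zero $\K$-theory. Therefore, $\K_*(\Calk\otimes_{\max}A)\cong\K_{*+1}(A)$ for all~$A$, and the analogue of~$\mu_\Calk$ for $\otimes_{\max}$ is just~$\mu$.

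  The two maps do behave differently. Apply Theorem~\ref{the:fg} to $\Gamma=\Z^2$. The class~$x$ of the torus pairs non-trivially with $\Ho^2(G;\Q)$, so that $\mu(x)$ has infinite order by a theorem of Hanke and Schick~\cite{HS}. But $\mu_\Calk(x)=0$, and every $\KK$-morphism from $C^*(G)$ to a separable exact $C^*$-algebra annihilates~$\mu(x)$.
\end{remark}

\subsection{Kasparov modules and Lefschetz numbers}

For $\alpha\in\KK^G_*(\C,B)$, let $\ind\alpha\in\K_*(B)$ be the class obtained by forgetting the group action.

\begin{corollary}
  \label{cor:Lef}
  Let~$G$ be negligible and let~$B$ be separable and exact. Every $\alpha\in\KK^G_*(\C,B)$ is equal to $\ind\alpha$ with the trivial action. Thus~$\alpha$ pairs trivially with the reduced $\K$-homology of~$BG$, and
  \[
  L(\psi,\alpha)=\Bigl(\sum_\sigma n_\sigma\Bigr)\cdot\ind\alpha
  \]
  in the situation of~\eqref{eq:Lef}. In particular, $\KK^G_0(\C,\C)=\Z$ and $\KK^G_1(\C,\C)=0$.
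\end{corollary}

\begin{proof}
  The first assertion restates that $\KK_*(I(G),B)=0$. The trivial representation maps each~$p_\sigma$ to~$1$.
\end{proof}

\begin{example}
  Let~$G$ be the second group in Theorem~\ref{the:fp} and let $H\subseteq G$ have order~$2$, with averaging projection~$p_H$. Let~$Y$ be a wedge of two circles and let $X=G/H\sqcup(G\times Y)$. The equivariant Euler characteristic $\Lef(\ID_X)$ has index $[p_H]-[1]$. This class has infinite order because its canonical trace is~$-1/2$. Yet all its twisted Lefschetz numbers with separable exact coefficients vanish.
\end{example}

\section{Groups from a tower of expanders}
\label{sec:tower}

We construct one infinite labelled graph. It will serve to embed each countable group~$\Gamma$ in a finitely generated group $W(\Gamma)$. Section~\ref{sec:Toeplitz} shows that this embedding is negligible.

\subsection{Description of the tower}
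\label{sec:describe_tower}

Fix $s_1,s_2,s_3\in\SL_2(\Z)$ that freely generate a free group. Bourgain and Gamburd~\cite{BG} prove that generators of a Zariski dense subgroup of $\SL_2(\Z)$ make the groups $X_k=\SL_2(\Z/p^k)$, $k\ge1$, into a family of expanders for any sufficiently large prime~$p$. We apply this to $s_1,s_2$ and fix~$p$. Thus there is~$C$ such that
\begin{equation}
  \label{eq:Poincare}
  \Av_x\|g(x)-\Av_y g(y)\|^2\le
  C\sum_{i=1}^2\Av_x\|g(xs_i)-g(x)\|^2
\end{equation}
for all~$k$ and all maps~$g$ from~$X_k$ to a Hilbert space. Here~$\Av_x$ is the average over~$X_k$. We have $|X_k|\le p^{3k}$ and $|X_{k+1}|=p^3|X_k|$.

Choose a lift $\tilde x\in X_{k+1}$ for each $x\in X_k$ and put $\nu(x)=\tilde xs_3$. The map~$\nu$ is injective. The \emph{tower}~$T$ is the graph with vertex set $\bigsqcup_{k\ge k_0}X_k$ and with edges
\[
x\to xs_1,\qquad x\to xs_2,\qquad x\to\nu(x)
\]
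of \emph{types} $1$, $2$ and~$3$. We call~$X_k$ the \emph{level}~$k$ and specify~$k_0$ below. A vertex has at most one incoming and one outgoing edge of each type. Paths may traverse edges in either direction. They are \emph{reduced} if they do not backtrack.

\begin{lemma}
  \label{lem:girth}
  There is $\kappa\in(0,1]$, independent of~$k_0$, such that a closed reduced path of length $L\ge1$ in~$T$ only visits levels $k\le L/\kappa$.
\end{lemma}

\begin{proof}
  Let~$k$ be the lowest level on the path and reduce all its vertices modulo~$p^k$. An edge of type~$i$ becomes right multiplication by~$s_i$. So the types spell a matrix $g\ne1$ of word length~$L$ with $g\equiv1\bmod p^k$. The entries of~$g$ are at most exponential in~$L$, so that~$k$ is at most a constant times~$L$. The other levels on the path are at most $k+L$.
\end{proof}

Fix an integer~$r$ with $2^{-r}\le\kappa/14$ and let $k_0=2^{r+2}$. Then $\kappa k_0\ge56$.

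A colouring of the edges by a set~$S$ assigns to each path a word in $S^{\pm1}$, where the exponents record the directions. The next lemma adapts the method of~\cite{Osajda}.

\begin{lemma}
  \label{lem:colour}
  There is a colouring~$c$ of the edges of~$T$ by a finite set~$S$ with the following properties. The colour of an edge determines its type. Distinct edges with a common vertex have different colours. If a reduced path starts at level~$k$ and has length at least $\kappa k/14$, then no other reduced path has the same word.
\end{lemma}

\begin{proof}
  For $j\ge r+2$, let~$B_j$ be the finite subgraph spanned by the levels in $[2^j,2^{j+2})$, and let $\ell_j=2^{j-r}$. Reduced paths of length at most~$\ell_j$ in~$B_j$ are embedded by Lemma~\ref{lem:girth}. There are at most $a^{\ell_j}$ reduced paths of length~$\ell_j$ in~$B_j$, where $a=6p^{12\cdot2^r}$. Let $q=(120a)^2$. We successively choose maps~$c_j$ from the edges of~$B_j$ to $\{1,\dotsc,q\}$ with the following property.
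  \begin{itemize}
  \item[($*$)] Let $i\le j$, and let $P\subseteq B_j$ and $P'\subseteq B_i$ be reduced paths of length~$\ell_i$ with the same sequence of types and directions. If $c_j(P)=c_i(P')$, then $i=j$ and $P=P'$.
  \end{itemize}

  Given the~$c_i$ for $i<j$, choose~$c_j$ uniformly at random. Each possible violation of~($*$) is an event~$E$ that depends on at most~$2\ell$ edges, where $\ell=\ell_i$. Its probability is~$q^{-\ell}$ if $i<j$. If $i=j$ and $P\ne P'$, then the $m$th edges of $P$ and~$P'$ differ for every~$m$, because the types and directions agree. So the required equalities partition a set of at least~$\ell$ edges into classes of size at least two. Hence the probability is at most $q^{-\ell/2}$ in all cases.

  An edge is involved in at most $2\ell\,5^{\ell-1}a^\ell\le(10a)^\ell$ events of length~$\ell$. Give these the weight $x(E)=(30a)^{-\ell}$. The events that involve a given edge then have total weight at most $\sum_{\ell\ge1}3^{-\ell}=1/2$. Therefore,
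  \[
  x(E)\prod_{E'}\bigl(1-x(E')\bigr)\ge(30a)^{-\ell}\,2^{-2\ell}=q^{-\ell/2},
  \]
  where~$E'$ runs through the events that share an edge with~$E$. This is the hypothesis of the Lov\'asz Local Lemma \cite[Lemma~5.1.1]{AS}. So some~$c_j$ avoids all the events.

  Graphs~$B_j$ whose indices have the same parity are disjoint. We let $c(e)$ consist of four entries. The first is the type of~$e$. The second is its colour in a proper edge colouring with $11$ colours. The third is $c_j(e)$ if $e\in B_j$ for an even~$j$, and a blank if there is no such~$j$. The fourth is the same for odd~$j$.

  Let~$P$ be a path as in the statement, with $2^j\le k<2^{j+1}$. It has an initial segment of length $\ell_j\le2^{j-1}$. This segment lies in~$B_j$ if it stays at levels at least~$2^j$, and in~$B_{j-1}$ otherwise. Call this graph~$B_i$. If~$P'$ has the same word, then its initial segment has no blanks for the parity of~$i$, so that it lies in a single~$B_{i'}$ of that parity. By~($*$), the initial segments of length $\ell_{\min(i,i')}$ agree. Hence $P=P'$.
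\end{proof}

Let~$F$ be the free group on~$S$. We give the edge~$e$ the \emph{label}
\[
w(e)=c(e)^3\,b(e)\,c(e)^3\in F,\qquad b(e)\in S\cup\{1\}.
\]
We put $b(e)=1$ on edges of types $2$ and~$3$. On edges of type~$1$, we want~$b$ to look independent of~$c$.

Let~$\lambda$ be the uniform probability measure on $S\cup\{1\}$. Let $e_i(x)$ be the edge from $xs_1^{i-1}$ to $xs_1^i$. For uniformly distributed $x\in X_k$, consider the joint law of the sequences $\bigl(c(e_i(x))\bigr)_{i=1}^m$ and $\bigl(b(e_i(x))\bigr)_{i=1}^m$. Let $d_{k,m}$ be its $\ell^1$-distance from the product of the law of the first sequence with~$\lambda^m$.

\begin{lemma}
  \label{lem:b}
  We can choose~$b$ such that $\lim_{k\to\infty}d_{k,m}=0$ for all~$m$, and such that no non-trivial homomorphism from~$F$ to a finite group kills the labels of all cycles of type~$1$.
\end{lemma}

\begin{proof}
  First choose the $b(e)$ independently with law~$\lambda$. For $m<\kappa k$, the edges $e_1(x),\dotsc,e_m(x)$ are distinct. So the frequency of each pair of sequences has the desired expectation. Its variance is at most $2m/|X_k|$ because each of these paths shares edges with fewer than~$2m$ others. Hence the expectation of $\sum_{m\le k}2^{-m}d_{k,m}$ tends to~$0$. On each level, we take a choice of~$b$ that minimises this sum.

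  Now list the non-trivial homomorphisms from~$F$ to finite symmetric groups as $(\rho_k)_{k\ge k_0}$. Pick a cycle of type~$1$ in~$X_k$, an edge~$e$ on it, and $s\in S$ with $\rho_k(s)\ne1$. For at least one of the choices $b(e)=1$ and $b(e)=s$, the label of the cycle is not killed by~$\rho_k$. Changing $b(e)$ alters $d_{k,m}$ by at most $2m/|X_k|$.
\end{proof}

After the constants have been fixed, each choice above can be made by a finite search. So we may assume that the labelled tower is computable.

\subsection{The groups and their homology}
\label{sec:homology}

Number the elements of~$X_k$ in a computable way as $x_1,x_2,\dotsc$. Let $Y_{k,j}$ be the set of those~$x_i$ for which~$2^j$ is the largest power of~$2$ dividing~$i$. Then
\begin{equation}
  \label{eq:density}
  \lim_{k\to\infty}|Y_{k,j}|/|X_k|=2^{-j-1}.
\end{equation}

Let~$\Gamma$ be a group with a generating sequence $\gamma_0=1,\gamma_1,\gamma_2,\dotsc$. The edge $x\to\nu(x)$ gets the \emph{voltage}~$\gamma_j$ if $x\in Y_{k,j}$. Edges of types $1$ and~$2$ get the voltage~$1$.

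Let~$\Theta$ be the subdivision of~$T$ in which each edge~$e$ becomes a path spelling $w(e)$. It is immersed in the wedge of circles~$R$ with $\pi_1R=F$. So $N=\pi_1\Theta$ is a subgroup of~$F$, which does not depend on~$\Gamma$. The voltages define a homomorphism $v\colon N\to\Gamma$. It is surjective because the edges of voltage~$1$ connect all vertices and each~$\gamma_j$ occurs. We define
\[
W(\Gamma)=F/\langle\!\langle\ker v\rangle\!\rangle,
\qquad
\iota\colon\Gamma=N/\ker v\to W(\Gamma).
\]
If the relations among the~$\gamma_j$ are recursively enumerable, then $W(\Gamma)$ is recursively presented.

For a vertex~$x$ of~$T$, let $f(x)\in W(\Gamma)$ be the label of a path of voltage~$1$ from the base point to~$x$. This is well-defined. For an edge $e\colon x\to y$ of voltage~$\gamma$, we have
\begin{equation}
  \label{eq:f}
  w(e)=f(x)^{-1}\,\iota(\gamma)\,f(y)\qquad\text{in $W(\Gamma)$.}
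\end{equation}

\begin{proposition}
  \label{pro:homology}
  The map~$\iota$ is injective, and $W(\Gamma)$ is torsion-free if\/~$\Gamma$ is. For $n\ge2$, there is an exact sequence
  \[
  0\to\Ho_n(\Gamma)\xrightarrow{\iota_*}\Ho_n\bigl(W(\Gamma)\bigr)
  \xrightarrow{\partial}\Ho_{n-1}(N),
  \]
  which is natural for homomorphisms that preserve the generating sequences.
\end{proposition}

The proof is a graphical small cancellation argument of the kind found in \cite{Gromov,Gruber}. We include it because~$\Theta$ is infinite and carries voltages.

\begin{lemma}
  \label{lem:piece}
  Let~$P$ be a path that winds along a cyclically reduced loop~$Z$ in~$\Theta$. If another path~$P'$ in~$\Theta$ has the same label, then $|P|<|Z|/6$.
\end{lemma}

\begin{proof}
  Let~$Z$ consist of~$L$ edges of~$T$. Then $|Z|\ge6L$, and $L\ge56$ by Lemma~\ref{lem:girth}. Suppose that $|P|\ge L$. Then~$P$ contains a path~$P_0$ of at least $L/7-4\ge L/14$ edges of~$T$ that keeps distance at least~$3$ from both ends of~$P$.

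  Consider a position on a reduced path in~$\Theta$ at distance at least~$3$ from its ends. It is a vertex of~$T$ if and only if the label there has the form $y^3\cdot z^3$ with different letters $y,z\in S^{\pm1}$. Hence the part of~$P'$ that corresponds to~$P_0$ is a reduced path in~$T$ with the same word of colours. The levels on~$Z$ are at most $L/\kappa$, so that this path is equal to~$P_0$ by Lemma~\ref{lem:colour}. Since $\Theta\to R$ is an immersion, $P=P'$.
\end{proof}

A \emph{diagram} is a sphere~$\Sigma$ with finitely many holes, a map $h\colon\Sigma\to R$, and a lift of $h|_{\partial\Sigma}$ to~$\Theta$. A \emph{cut} is one of the following:
\begin{enumerate}
\item a simple closed curve with holes on both sides whose image is null-homotopic;
\item a properly embedded arc on which~$h$ is constant, whose ends have the same image in~$\Theta$, and which either joins two holes or has further holes on both sides.
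\end{enumerate}
We may cut~$\Sigma$ along it, capping off the curve in the first case and extending the lift constantly along the arc in the second case. This produces one or two diagrams, each with fewer holes.

\begin{lemma}
  \label{lem:cut}
  A diagram with at least one hole whose boundary loops are all essential in~$\Theta$ is homotopic to a diagram with a cut.
\end{lemma}

\begin{proof}
  Make the boundary loops cyclically reduced and make~$h$ transverse to the midpoints of the edges of~$R$. The preimage of the midpoints consists of circles and arcs. Each boundary letter is the end of one arc, and the two ends of an arc carry inverse letters. Consider the planar graph whose vertices are the holes and whose edges are the arcs. If it is disconnected, then a boundary curve of a thin neighbourhood of one component is a cut, since its image misses the midpoints.

  Assume that the graph is connected and that there is no cut. No face has only one side because the boundary words are cyclically reduced. So an arc from a hole to itself has further holes on both sides. Hence the two ends of each arc lie on different edges of~$\Theta$. A sequence of~$m$ arcs in which consecutive arcs bound a face with two sides therefore gives two different paths of length~$m$ with the same label. By Lemma~\ref{lem:piece}, it occupies less than a sixth of the boundary loop at either end. Collapse each maximal such sequence to one edge. We get a connected planar graph whose vertices have degree at least~$7$ and whose faces have at least~$3$ sides. This contradicts Euler's formula.
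\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{pro:homology}}]
  Write $G=W(\Gamma)$. An element of~$N$ that is trivial in~$G$ is a distinguished boundary loop of a diagram whose other boundary loops have voltage~$1$. We show by induction on the number of holes that the distinguished loop has voltage~$1$ as well.

  This is clear if it is inessential. Other inessential loops may be capped off. So we may assume that there is a cut. For a closed curve, we keep the side with the distinguished hole. An arc between two holes merges them and multiplies their voltages, so that induction applies. An arc from a hole to itself splits a boundary loop~$Z$ into loops $Z_1$ and~$Z_2$ in two smaller diagrams. If~$Z$ is distinguished, both have voltage~$1$ by induction. Otherwise, let~$Z_1$ belong to the diagram without the distinguished hole. Induction shows that~$Z_1$ has voltage~$1$. Then so has~$Z_2$, and induction applies to the other diagram. Thus~$\iota$ is injective.

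  The double mapping cylinder of $R\leftarrow\Theta\to B\Gamma$ has fundamental group~$G$. Let~$\tilde R$ be the Cayley graph of~$G$ and let $\tilde\Theta=\Theta\times_R\tilde R$. Since~$\iota$ is injective, the universal cover of the double mapping cylinder is homotopy equivalent to the $2$-complex~$\Omega$ obtained by attaching to~$\tilde R$ a cone on each component of~$\tilde\Theta$. The boundary map embeds $\pi_2\Omega=\Ho_2(\Omega)$ into $\Ho_1(\tilde\Theta)$. By transversality, any class in its image is a sum of boundary classes of diagrams with a lift to $(\tilde R,\tilde\Theta)$. The ends of a cutting arc have the same image in~$\Theta$ and in~$\tilde R$, hence in~$\tilde\Theta$. So cutting preserves the total boundary class, as does capping off an inessential loop. By Lemma~\ref{lem:cut} and induction, this class vanishes. Hence~$\Omega$ is contractible.

  The double mapping cylinder is therefore a model for~$BG$. Its Mayer--Vietoris sequence is the asserted exact sequence because $N$ and~$F$ are free. An element of prime order in~$G$ has a fixed point in the finite-dimensional contractible complex~$\Omega$. The only non-trivial stabilisers are those of the cone points, which are conjugates of~$\iota(\Gamma)$. This proves the claim about torsion.
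\end{proof}

\section{The Toeplitz algebra of the tower}
\label{sec:Toeplitz}

In this section, $G=W(\Gamma)$, and we view~$\Gamma$ as a subgroup of~$G$. First we show that the sets $f(X_k)$ equidistribute in all representations. Then we use the edges of type~$3$ to move $C^*(\Gamma)$ up the tower.

\subsection{An ergodic theorem}

For a vector~$\xi$ in a unitary representation~$\pi$ of~$G$, let $\delta(\xi)=\max_{s\in S}\|\pi(s)\xi-\xi\|$. Let $\pi(\lambda)$ be the average of $\pi(b)$ with respect to~$\lambda$, and let $n_S=|S|+1$. For independent $b,b'$ with law~$\lambda$,
\begin{equation}
  \label{eq:drop}
  \|\xi\|^2-\|\pi(\lambda)^*\xi\|^2
  =\tfrac12\Av\|\pi(b)^{-1}\xi-\pi(b')^{-1}\xi\|^2
  \ge n_S^{-2}\delta(\xi)^2.
\end{equation}
We abbreviate $u(x,m)=w(e_1(x))\dotsm w(e_m(x))=f(x)^{-1}f(xs_1^m)$.

\begin{lemma}
  \label{lem:T}
  There is $\rho<1$ with $\|\pi(\lambda)\|\le\rho$ for all unitary representations~$\pi$ of~$G$ without non-zero invariant vectors.
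\end{lemma}

\begin{proof}
  Apply~\eqref{eq:Poincare} to $x\mapsto\pi(f(x))\xi$. Since labels have length at most~$7$, we get a constant $C_1\ge1$ with
  \[
  \Av_x\|\pi(u(x,m))\xi-\xi\|^2\le C_1^2\,\delta(\xi)^2
  \qquad\text{for all $k$, $m$, $\pi$, $\xi$.}
  \]
  Let $k\to\infty$ along a subsequence on which the laws of all the sequences of colours converge. By Lemma~\ref{lem:b}, we get a random sequence $(c_i)_{i\ge1}$ in~$S$ and an independent sequence $(b_i)$ of independent variables with law~$\lambda$, such that the same inequality holds with $u(x,m)$ replaced by $\prod_{i=1}^mc_i^3b_ic_i^3$. Put
  \[
  \xi_0=\xi,\qquad
  \xi_m=\pi(c_m)^{-3}\,\pi(\lambda)^*\,\pi(c_m)^{-3}\,\xi_{m-1}.
  \]
  Passing to inverses and averaging over the~$b_i$ gives $\Av\|\xi_m-\xi\|^2\le C_1^2\delta(\xi)^2$.

  We have $\delta(\eta)\le7\delta(\pi(c)^{-3}\eta)$ for all~$\eta$ and all $c\in S$. So~\eqref{eq:drop} yields
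  \[
  \delta(\xi_{m-1})^2\le49n_S^2\bigl(\|\xi_{m-1}\|^2-\|\xi_m\|^2\bigr).
  \]
  Thus $\delta(\xi_m)\to0$ for every sequence~$(c_i)$. By Fatou's Lemma, there is a sequence with $\liminf\|\xi_m-\xi\|\le C_1\delta(\xi)$. Hence there is~$\xi'$ with $\|\xi'-\xi\|\le2C_1\delta(\xi)$ and $\delta(\xi')\le\delta(\xi)/2$. Iteration gives an invariant vector within distance $4C_1\delta(\xi)$ of~$\xi$. This vector is~$0$, so that $\|\xi\|\le4C_1\delta(\xi)$. The claim now follows from~\eqref{eq:drop}.
\end{proof}

\begin{proposition}
  \label{pro:ergodic}
  Let~$\pi$ be a unitary representation of~$G$ without non-zero invariant vectors and let~$\eta$ be a unit vector. The operator norm of the matrix
  \[
  \Bigl(|X_k|^{-1}\bigl\langle\pi(f(x))\eta,\pi(f(y))\eta\bigr\rangle\Bigr)_{x,y\in X_k}
  \]
  tends to~$0$ for $k\to\infty$.
\end{proposition}

\begin{proof}
  Cycles of type~$1$ have voltage~$1$. So~$G$ has no non-trivial finite quotients by Lemma~\ref{lem:b}. Finitely generated linear groups are residually finite, so that all finite-dimensional representations of~$G$ are trivial. Hence~$\pi$ has no non-zero finite-dimensional subrepresentations. Therefore, the conjugation representation~$\sigma$ on Hilbert--Schmidt operators has no non-zero invariant vectors.

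  Let~$\theta$ be the projection onto~$\C\eta$. The Gram matrix in the statement has the same operator norm as $\Av_x\sigma(f(x))\theta$. We estimate the Hilbert--Schmidt norm of the latter. Lemma~\ref{lem:T} for~$\sigma$ and the definition of $d_{k,m}$ give
  \[
  \bigl|\Av_x\langle\theta,\sigma(u(x,m))\theta\rangle\bigr|\le\rho^m+d_{k,m}.
  \]
  Right multiplication by~$s_1$ preserves the uniform measure on~$X_k$. So, for every~$n$,
  \[
  \bigl\|\Av_x\sigma(f(x))\theta\bigr\|_2^2
  \le\Av_x\Bigl\|\frac1n\sum_{i=1}^n\sigma\bigl(f(xs_1^i)\bigr)\theta\Bigr\|_2^2
  \le\frac1{n^2}\sum_{i,j=1}^n\bigl(\rho^{|i-j|}+d_{k,|i-j|}\bigr),
  \]
  with $d_{k,0}=0$. Let $k\to\infty$ and then $n\to\infty$.
\end{proof}

\subsection{Description of the Toeplitz embedding}

Let $\Hils=\ell^2(\bigsqcup_{k\ge k_0}X_k)$. Let~$\ell^2$ have the basis $(\varepsilon_k)_{k\ge k_0}$, and let $\Toep\subseteq\Bound(\ell^2)$ be the Toeplitz algebra, generated by the shift $t\colon\varepsilon_k\mapsto\varepsilon_{k+1}$. We write $A=C^*(G)$ and view $\Bound(\Hils)\otimes A$ as an algebra of adjointable operators on the Hilbert module $\Hils\otimes A$. The vectors
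\[
\zeta_k=|X_k|^{-1/2}\sum_{x\in X_k}\delta_x\otimes f(x)^{-1}\in\Hils\otimes A
\]
are orthonormal. They define an adjointable isometry
\[
V\colon\ell^2\otimes A\to\Hils\otimes A,\qquad
\varepsilon_k\otimes a\mapsto\zeta_ka.
\]
The projection $P=VV^*$ is the direct sum of the matrices
\[
P_k=\bigl(|X_k|^{-1}f(x)^{-1}f(y)\bigr)_{x,y\in X_k}.
\]

\begin{lemma}
  \label{lem:Psi}
  The formula $\Psi(z)=V(\ID\otimes\iota)(z)V^*$ defines a $^*$-homomorphism
  \[
  \Psi\colon\Toep\otimes I(\Gamma)\to\Bound(\Hils)\otimes I(G).
  \]
\end{lemma}

\begin{proof}
  The point is that the range lies in the spatial tensor product. Let $\Delta\in\Bound(\Hils)$ be the Laplacian for the edges of types $1$ and~$2$. By~\eqref{eq:Poincare}, $0$~is isolated in its spectrum, and its kernel consists of the functions that are constant on each level. Let~$U$ be the diagonal unitary on $\Hils\otimes A$ with entries $f(x)$. Then~$P$ is the kernel projection of $U^*(\Delta\otimes1)U$. By~\eqref{eq:f}, this operator is a finite sum of elementary tensors, since there are only finitely many labels. Functional calculus gives $P\in\Bound(\Hils)\otimes A$.

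  Hence the operators~$z$ on $\ell^2\otimes A$ with $VzV^*\in\Bound(\Hils)\otimes A$ form a unital $C^*$-algebra~$\mathcal A$. It contains $\Comp(\ell^2)\otimes A$, and it contains $V^*yV$ for all $y\in\Bound(\Hils)\otimes A$. We apply this to
  \[
  y_j=\sum_k\sum_{x\in Y_{k,j}}
  |\delta_x\rangle\langle\delta_{\nu(x)}|\otimes w\bigl(x\to\nu(x)\bigr).
  \]
  Grouping the terms by their labels writes~$y_j$ as a finite sum of partial isometries tensored with group elements. Equation~\eqref{eq:f} gives
  \[
  \langle\zeta_k,y_j\zeta_{k+1}\rangle
  =\frac{|Y_{k,j}|}{\sqrt{|X_k|\,|X_{k+1}|}}\;\gamma_j,
  \]
  and all other matrix entries of $V^*y_jV$ vanish. By~\eqref{eq:density}, $V^*y_jV$ differs from $2^{-j-1}p^{-3/2}\,t^*\otimes\gamma_j$ by an element of $\Comp(\ell^2)\otimes A$. Thus $t^*\otimes\gamma_j\in\mathcal A$ for all~$j$. Since $\gamma_0=1$, we get $t\otimes1\in\mathcal A$, and then $1\otimes\gamma_j=(t^*\otimes\gamma_j)(t\otimes1)\in\mathcal A$.

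  So~$\Psi$ maps $\Toep\otimes C^*(\Gamma)$ into $\Bound(\Hils)\otimes A$. On $\Toep\otimes I(\Gamma)$, the trivial representation annihilates all matrix entries of its values.
\end{proof}

For a $C^*$-algebra~$D$ and a Hilbert space~$\Hils'$, let
\[
J(\Hils',D)=\ker\bigl(\Bound(\Hils')\otimes D\to\Calk(\Hils')\otimes D\bigr).
\]
Slice maps separate the points of a spatial tensor product. So $z\in J(\Hils',D)$ if and only if $(\ID\otimes\omega)(z)$ is compact for all states~$\omega$ of~$D$ or, equivalently, for all bounded functionals. The ideal $J(\Hils',D)$ contains $\Comp(\Hils')\otimes D$, with equality if~$D$ is exact.

\begin{lemma}
  \label{lem:J}
  The tensor product of\/~$\Psi$ with the identity on $\Bound(\Hils')$ restricts to a $^*$-homomorphism
  \[
  \Psi'\colon\Toep\otimes J\bigl(\Hils',I(\Gamma)\bigr)\to
  J\bigl(\Hils\otimes\Hils',I(G)\bigr).
  \]
  In particular, for $\Hils'=\C$, the range of\/~$\Psi$ lies in $J(\Hils,I(G))$.
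\end{lemma}

\begin{proof}
  Since the target is an ideal, it suffices to treat elements $1\otimes a$ with $a\ge0$. Then $\Psi'(1\otimes a)$ is block diagonal, and its $k$th block~$z_k$ satisfies $0\le z_k\le\|a\|\,P_k\otimes1_{\Hils'}$. Let~$\omega$ be a state of $I(G)$. The slice of~$z_k$ by~$\omega$ is a finite matrix whose entries are slices of~$a$. Hence it is compact.

  The GNS representation of~$\omega$ is non-degenerate on $I(G)$. So it comes from a representation of~$G$ without non-zero invariant vectors. Extend~$\omega$ to~$A$ as a vector state. Then $\|(\ID\otimes\omega)(P_k)\|\to0$ by Proposition~\ref{pro:ergodic}. So the slices of the~$z_k$ tend to~$0$ in norm, and the slice of $\Psi'(1\otimes a)$ is compact.
\end{proof}

\subsection{Computing the induced maps}

\begin{proposition}
  \label{pro:negligible}
  The embedding $\iota\colon\Gamma\to W(\Gamma)$ is negligible.
\end{proposition}

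\begin{proof}
  Let $e=1-tt^*\in\Toep$. For any~$D$, the map $D\to\Toep\otimes D$, $a\mapsto e\otimes a$, vanishes in $\K$-theory, and in $\KK$ if~$D$ is separable. Indeed, $a\mapsto1\otimes a$ is the orthogonal sum of this map and its own conjugate by the isometry $t\otimes1$. On the other hand,
  \[
  \Psi(e\otimes a)=\zeta_{k_0}\,\iota(a)\,\zeta_{k_0}^*.
  \]
  A partial isometry in $\Comp(\Hils)\otimes A$ conjugates this map to $a\mapsto e'\otimes\iota(a)$ for a rank-one projection $e'\in\Comp(\Hils)$.

  We first treat the Calkin algebra. Let~$\Hils'$ be separable and infinite-dimensional. An Eilenberg swindle shows that $\K_*(\Bound(\Hils')\otimes D)=0$. So the boundary map is a natural isomorphism
  \[
  \K_{*+1}\bigl(\Calk(\Hils')\otimes D\bigr)\cong\K_*\bigl(J(\Hils',D)\bigr).
  \]
  By Lemma~\ref{lem:J} and the first paragraph, the composite
  \[
  J\bigl(\Hils',I(\Gamma)\bigr)\xrightarrow{\ID\otimes\iota}
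  J\bigl(\Hils',I(G)\bigr)\xrightarrow{z\mapsto e'\otimes z}
  J\bigl(\Hils\otimes\Hils',I(G)\bigr)
  \]
  vanishes in $\K$-theory. If we identify $\Hils\otimes\Hils'$ with~$\Hils'$, the second map becomes conjugation by an isometric multiplier. So it is invertible in $\K$-theory. Hence~$\iota$ induces zero on $\K_*(\Calk\otimes I(\Gamma))$.

  Now let~$B$ be separable and exact and let $\alpha\in\KK_1(I(G),B)$. We may assume~$B$ to be stable. By~\cite{Kas80}, $\alpha$~is the class of an extension
  \[
  0\to B\to E\to I(G)\to0
  \]
  with a completely positive contractive section~$s$. This extension remains exact after tensoring with $\Bound(\Hils)$. The description of~$J$ by slices shows that $\ID\otimes s$ maps $J(\Hils,I(G))$ into $J(\Hils,E)$. It also shows that $J(\Hils,E)$ meets $\Bound(\Hils)\otimes B$ in $J(\Hils,B)$. This is equal to $\Comp(\Hils)\otimes B$ because~$B$ is exact. So we get a semi-split extension
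  \[
  0\to\Comp(\Hils)\otimes B\to J(\Hils,E)\to J\bigl(\Hils,I(G)\bigr)\to0.
  \]
  Over $\Comp(\Hils)\otimes I(G)$, it is the stabilisation of the original extension. Its pull-back along~$\Psi$ is therefore a class in $\KK_1(\Toep\otimes I(\Gamma),B)$ whose restriction along $a\mapsto e\otimes a$ is~$\iota^*\alpha$. Hence $\iota^*\alpha=0$. To treat $\KK_0$, replace~$B$ by $C_0(\R)\otimes B$.
\end{proof}

\section{From negligible embeddings to negligible groups}
\label{sec:groups}

\subsection{An amalgam}

Once a group has a negligible embedding into itself, one amalgamated product suffices to make it negligible.

\begin{proposition}
  \label{pro:double}
  Let~$M$ be a group with at least three elements and let $\varphi\colon M\to M$ be injective and negligible. Then~$M$ embeds in a negligible group $D(M)$ such that, for $n\ge2$, the kernel of $\Ho_n(M)\to\Ho_n(D(M))$ is contained in the range of $1-\varphi_*$. If~$M$ is finitely generated, so is $D(M)$. In that case, $D(M)$ also inherits each of the properties of being torsion-free, recursively presented or finitely presented.
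\end{proposition}

\begin{proof}
  Let $L=M_1*M_2$ with two copies of~$M$. Take distinct non-trivial elements $m,m'\in M$, with copies $m_i,m_i'\in M_i$. The subgroups
  \[
  m_2M_1m_2^{-1},\qquad m_1M_2m_1^{-1},\qquad
  m_2'M_1(m_2')^{-1},\qquad m_1'M_2(m_1')^{-1}
  \]
  are the stabilisers of the four leaves of a finite subtree of the Bass--Serre tree of~$L$. Edge stabilisers are trivial. So a non-trivial element that fixes a leaf maps the complement of the half-tree behind that leaf into this half-tree. By the Ping-Pong Lemma, the four subgroups generate their free product. This gives an embedding of $H=M*M*M*M$ into~$L$.

  Precompose it with $\ID*\ID*\varphi*\varphi$ and with $\varphi*\varphi*\ID*\ID$. Let $D(M)=L*_HL$ be the amalgam along these two embeddings, and embed~$M$ as~$M_1$ in the first copy of~$L$. The finiteness properties and the absence of torsion are clear.

  Let~$\Fun$ be as in Definition~\ref{def:negligible}. By Lemma~\ref{lem:MV}, both $\Fun(H)$ and $\Fun(L)\oplus\Fun(L)$ are isomorphic to $\Fun(M)^4$. The map between them is the identity because $\Fun(\varphi)=0$ and inner automorphisms act trivially. So $\Fun(D(M))=0$, again by Lemma~\ref{lem:MV}.

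  Suppose that $x\in\Ho_n(M)$ vanishes in $D(M)$. The Mayer--Vietoris sequence provides $y_1,y_3\in\Ho_n(M)$ with $x=y_1+\varphi_*y_3$ and $\varphi_*y_1+y_3=0$. Thus $x=(1-\varphi_*)(1+\varphi_*)y_1$.
\end{proof}

\subsection{Proofs of the embedding theorems}

\begin{proof}[Proof of Theorem~\textup{\ref{the:fg}}]
  Replacing~$\Gamma$ by $\Gamma*\Z$, we may assume~$\Gamma$ to be infinite. We first solve the equation $M=W(M*\Gamma)$. Whenever~$M$ is a quotient of~$F$, we generate $M*\Gamma$ by the sequence that consists of~$1$, the elements of~$S$, and a fixed generating sequence of~$\Gamma$. Put
  \[
  M_0=F,\qquad M_{j+1}=W(M_j*\Gamma).
  \]
  Each~$M_j$ is a quotient of~$F$. By induction, the identity on~$F$ induces surjections $q\colon M_j\to M_{j+1}$. Let~$M$ be their inductive limit. The kernel of $N\to M*\Gamma$ is the union of the kernels of the maps $N\to M_j*\Gamma$. Hence $M=W(M*\Gamma)$.

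  Let $\varphi\colon M\to M$ and $i\colon\Gamma\to M$ be the restrictions of $\iota\colon M*\Gamma\to M$. They are injective by Proposition~\ref{pro:homology}, and~$\varphi$ is negligible by Proposition~\ref{pro:negligible}. Let $G=D(M)$. This group is finitely generated and negligible and contains~$\Gamma$. If~$\Gamma$ is torsion-free, so are all~$M_j$, hence $M$ and~$G$. If~$\Gamma$ is recursively presented, then the~$M_j$ are recursively presented uniformly in~$j$, so that $M$ and~$G$ are recursively presented.

  Let $n\ge2$ and let $x\in\Ho_n(\Gamma)$ vanish in~$G$. Then $i_*x=y-\varphi_*y$ for some $y\in\Ho_n(M)$ by Proposition~\ref{pro:double}. We also write $\varphi\colon M_j\to M_{j+1}$ and $i\colon\Gamma\to M_{j+1}$ for the restrictions of~$\iota$ at the finite stages. They satisfy $q\varphi=\varphi q$ and $qi=i$. Homology commutes with inductive limits, so that there are $j$ and $y_j\in\Ho_n(M_j)$ with
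  \begin{equation}
    \label{eq:descent}
    q_*y_j=\varphi_*y_j+i_*x\qquad\text{in $\Ho_n(M_{j+1})$.}
  \end{equation}
  Proposition~\ref{pro:homology} gives exact sequences
  \[
  0\to\Ho_n(M_j)\oplus\Ho_n(\Gamma)\xrightarrow{(\varphi_*,i_*)}
  \Ho_n(M_{j+1})\xrightarrow{\partial}\Ho_{n-1}(N)
  \]
  with $\partial q_*=\partial$. If $j\ge1$, then~\eqref{eq:descent} implies $\partial y_j=0$. So $y_j=\varphi_*y_{j-1}+i_*x'$ for some $y_{j-1}$ and~$x'$. Applying~$q_*$ and comparing with~\eqref{eq:descent} yields $y_j=q_*y_{j-1}$ and $x'=x$. Thus~\eqref{eq:descent} holds for $j-1$ as well. Eventually we reach $j=0$, where $y_0\in\Ho_n(F)=0$. Then $i_*x=0$ in $\Ho_n(M_1)$, so that $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{the:fp}}]
  By Higman's theorem~\cite{Higman}, there is a finitely presented group~$U$ that contains every finitely generated recursively presented group. In particular, it contains $W(U)$. The composite $U\to W(U)\to U$ is injective and negligible. So $D(U)$ is finitely presented and negligible and contains all finitely presented groups.

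  There is also a finitely presented torsion-free group~$U'$ that contains every finitely generated, recursively presented, torsion-free group (see~\cite{Chiodo}). The same argument gives a finitely presented, torsion-free, negligible group $G_1=D(U')$. Let~$G_0$ be the group that Theorem~\ref{the:fg} produces from the free Abelian group of countably infinite rank. It embeds in $U'\subseteq G_1$. Put
  \[
  G=G_1*_{G_0}G_1.
  \]
  This group is torsion-free, and it is finitely presented because~$G_0$ is finitely generated. It is negligible by Lemma~\ref{lem:MV}. In the exact sequence
  \[
  \Ho_3(G;\Q)\to\Ho_2(G_0;\Q)\to\Ho_2(G_1;\Q)^2,
  \]
  the middle term is infinite-dimensional and the last term is finite-dimensional. Hence $\Ho_3(G;\Q)$ is infinite-dimensional.
\end{proof}

\section{Conclusion and outlook}
\label{sec:conclusion}

We have constructed groups with as much homology as desired whose full group $C^*$-algebras look like~$\C$ to $\K$-theory with Calkin coefficients and to Kasparov theory with exact coefficients. For these groups, a non-trivial index in the augmentation ideal can be detected by a Kasparov module only if the coefficient algebra is not exact. This applies to equivariant Lefschetz invariants as well as to higher signatures.

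The injectivity of the full assembly map without coefficients remains open. Our argument uses the spatial norm in Lemma~\ref{lem:Psi}, where conjugation by~$U$ transports the spectral gap of the expanders. Remark~\ref{rem:max} shows that the Toeplitz embedding cannot, in general, be lifted to the maximal tensor product. A counterexample along these lines would need a tower whose spectral gap, and whose equivalences between consecutive levels, persist in the maximal norm. We do not know whether a group can contain such a tower.

\begin{thebibliography}{99}

\bibitem{AS} N.~Alon and J.~H.~Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{BG} J.~Bourgain and A.~Gamburd, \emph{Expansion and random walks in $\SL_d(\Z/p^n\Z)$: I}, J. Eur. Math. Soc. \textbf{10} (2008), 987--1011.

\bibitem{Braga} B.~M.~Braga, C.~Gartland, G.~Lancien, P.~Motakis, E.~Perneck\'a and T.~Schlumprecht, \emph{Expanders prevent Property~(H)}, arXiv:2609.22416.

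\bibitem{Chiodo} M.~Chiodo, \emph{On torsion in finitely presented groups}, Groups Complex. Cryptol. \textbf{6} (2014), 1--8.

\bibitem{EM} H.~Emerson and R.~Meyer, \emph{Equivariant Lefschetz maps for simplicial complexes and smooth manifolds}, Math. Ann. \textbf{345} (2009), 599--630.

\bibitem{FG} P.~Fima and E.~Germain, \emph{The KK-theory of amalgamated free products}, arXiv:1510.02418.

\bibitem{GJV} M.~P.~Gomez Aparicio, P.~Julg and A.~Valette, \emph{The Baum--Connes conjecture: an extended survey}, arXiv:1905.10081.

\bibitem{Gromov} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003), 73--146.

\bibitem{Gruber} D.~Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations}, Trans. Amer. Math. Soc. \textbf{367} (2015), 2051--2078.

\bibitem{HS} B.~Hanke and T.~Schick, \emph{The strong Novikov conjecture for low degree cohomology}, Geom. Dedicata \textbf{135} (2008), 119--127.

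\bibitem{Higman} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser.~A \textbf{262} (1961), 455--475.

\bibitem{HLS} N.~Higson, V.~Lafforgue and G.~Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002), 330--354.

\bibitem{Kas80} G.~G.~Kasparov, \emph{The operator $K$-functor and extensions of $C^*$-algebras}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{44} (1980), 571--636.

\bibitem{Kas88} G.~G.~Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. \textbf{91} (1988), 147--201.

\bibitem{Conspectus} G.~G.~Kasparov, \emph{$K$-theory, group $C^*$-algebras, and higher signatures (conspectus)}, Novikov conjectures, index theorems and rigidity, Vol.~1, London Math. Soc. Lecture Note Ser. \textbf{226}, Cambridge Univ. Press, 1995, 101--146.

\bibitem{MTY} Q.~Ma, S.~Tiwari and G.~Yu, \emph{Decay rate and the Baum--Connes conjecture for high rank cocompact lattices}, arXiv:2612.24252.

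\bibitem{Mis} A.~S.~Mishchenko, \emph{Infinite-dimensional representations of discrete groups, and higher signatures}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{38} (1974), 81--106.

\bibitem{OpenAI} OpenAI, \emph{A torsion-free counterexample to reduced Baum--Connes injectivity}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Osajda} D.~Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem{Ozawa} N.~Ozawa, \emph{An application of expanders to $\Bound(\ell_2)\otimes\Bound(\ell_2)$}, J. Funct. Anal. \textbf{198} (2003), 499--510.

\bibitem{Pimsner} M.~V.~Pimsner, \emph{$KK$-groups of crossed products by groups acting on trees}, Invent. Math. \textbf{86} (1986), 603--634.

\bibitem{Silberman} L.~Silberman, \emph{Addendum to ``Random walk in random groups'' by M.~Gromov}, Geom. Funct. Anal. \textbf{13} (2003), 147--177.

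\end{thebibliography}

\end{document}
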